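\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{On rational points of projectivized cotangent bundles of toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Conj}{Conjecture}
\newtheorem{Rque}[Thm]{Remark}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\K{{\mathcal K}}
\def\D{{\mathcal D}}
\def\Sing{{\mathfrak S}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Log}{Log}

\begin{document}
\maketitle
\begin{center}
Abstract
\end{center}
We prove Manin's conjecture, with Peyre's constant, for the projectivized cotangent bundle of every smooth projective split toric variety over $\Q$. In general these varieties have no open orbit, and the number of equations of their universal torsors is unbounded in each dimension. The proof rests on a local limit theorem for the divisors of a system of linear forms.

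\begin{center}
R\'esum\'e
\end{center}
Nous \'etablissons la conjecture de Manin, avec la constante de Peyre, pour le fibr\'e cotangent projectivis\'e de toute vari\'et\'e torique projective, lisse et d\'eploy\'ee sur $\Q$.

\section{Introduction}

Let $V$ be a smooth projective split toric variety over $\Q$, of dimension $n\ge2$ and Picard number $b$. Let $T$ be its torus, $M$ the character lattice, $N$ the dual lattice and $\Sigma$ the fan. There are $r=n+b$ rays $\rho$. We write $v_\rho\in N$ for their primitive generators and put $L_\rho(z)=\langle z,v_\rho\rangle$. Let
$$X=\PP(T^*V)$$
be the variety of lines in the cotangent bundle, and $\zeta$ the class dual to the tautological line bundle. Then $X$ has dimension $2n-1$ and Picard number $b+1$, and $-K_X=n\zeta$ is big. The invariant one-forms identify $T^*V|_T$ with $T\times M_\Q$. We denote by $U\subset X$ the open set of pairs $(t,[z])$ with $t\in T$ and $\prod_\rho L_\rho(z)\ne0$.

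Fix a continuous family of norms $\|\cdot\|_t$ on the fibres of $T^*V(\R)$, and let $v_\infty$ be the symplectic volume of its unit ball bundle. A point $t\in T(\Q)$ extends to a section of the toric model of $V$ over $\Z$, and the cotangent space along this section is a lattice $M_t\subset M_\Q$. The corresponding anticanonical height is
$$H(t,[z])=\|z\|_t^{\,n}\qquad(z\text{ primitive in }M_t).$$
The conjecture of Manin (\cite{FMT}, \cite{BM}), in the form given to it by Peyre (\cite{Pe1}, \cite{Pe2}), makes the following prediction for $X$.

\begin{Conj}\label{conj}
Outside a thin set, the number of points of $X(\Q)$ of height at most $B$ is asymptotic to $c(X)B(\log B)^b$, where $c(X)$ is Peyre's constant.
\end{Conj}

For $V=\PP^n$ the variety $X$ is a flag variety and the conjecture is proved in \cite{FMT}. For $V=(\PP^1)^n$ it is toric, and \cite{BT} applies. Harmonic analysis, as used in these papers and in \cite{CT}, requires a group with an open orbit, and $X$ has none already when $V$ is the del Pezzo surface of degree six. The universal torsor method has been carried out for toric varieties \cite{Sa} and for higher-dimensional varieties such as those of \cite{BBS} and \cite{BBDG}, whose torsors are hypersurfaces. By \cite{HS}, the torsor of $X$ has $J-n$ equations in $J+r\le3J$ variables, where $J$ is the number of lines spanned by the rays. For fixed $n$ the number $J$ is unbounded, and such systems are out of reach of the classical circle method. To our knowledge, the conjecture was open even for toric surfaces $V$. We prove it for all $V$.

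\begin{Thm}\label{main}
As $B\to\infty$, we have
$$\#\{x\in U(\Q):H(x)\le B\}\sim c(X)\,B(\log B)^b .$$
\end{Thm}

The constant is made explicit in Proposition \ref{peyre}. We do not treat other number fields, or other metrics at the finite places.

The problem amounts to counting $z\in M$ together with divisors $x_\rho\mid L_\rho(z)$ such that $\sum_\rho(\log x_\rho)v_\rho$ lies in a bounded set. Without this last condition it is a correlation of divisor functions. Such correlations were evaluated by Matthiesen (\cite{Ma1}, \cite{Ma2}) by the method of Green, Tao and Ziegler, which was applied to weak approximation in \cite{BMS}. The extra condition divides the count by $(\log B)^n$, so the answer is smaller than the error terms in those results.

Following Hooley \cite{Ho}, we detect the condition by a Fourier integral over $\xi\in M_\R$. We then need an integrable majorant for the integrand. Each ray gives a decay in $L_\rho(\xi)$ with an exponent slightly above $1/2$, which is not enough in general. However, for a cotangent bundle the forms evaluated at $\xi$ are the same as those evaluated at $z$. This allows us to show that wherever the decay is insufficient, one of the forms is controlled by ordinary exponential sums, and for that form the exponent can be raised almost to $1$.

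Section 2 collects the results that we quote, and Section 3 contains the geometry. The majorant is constructed in Section 4 and is shown to bound the integrand in Section 5. The pointwise limit of the integrand is found in Section 6. The theorem is deduced in Section 7.

\section{Preliminaries}

Two of the forms $L_\rho$ are proportional only if the rays are opposite. We group the rays accordingly into {\em blocks} $\Sigma_1,\dots,\Sigma_J$, of sizes $r_j\in\{1,2\}$, and choose one form $\ell_j$ from each block. The $\ell_j$ are primitive and pairwise non-proportional. Put $M^\circ=\{z\in M:\prod_j\ell_j(z)\neq0\}$.

We write $\tau_k$ for the $k$-fold divisor function, $\tau=\tau_2$, and $e(\alpha)=e^{2\pi i\alpha}$. The largest divisor of $m$ with no prime factor above $y$ is denoted by $m_y$. A {\em region} is a convex subset of $M_\R$ contained in the ball of radius $CB$ about $0$. Implied constants may depend on $\Sigma$, on $C$ and on parameters declared fixed, and $B$ is always large. For a region $\K$ and fixed $c$, H\"older's inequality gives
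\begin{equation}\label{moments}
\sum_{z\in\K\cap M^\circ}\prod_j\tau(|\ell_j(z)|)^c\ll B^n(\log B)^{O(1)}.
\end{equation}
For any $q\geq 1$, there are $O(B^n/q)$ points $z\in\K\cap M^\circ$ such that $q$ divides one of the $\ell_j(z)$, and $O(B^n/q^2)$ such that $q$ divides two of them.

For a finitely supported $f:\Z\to\C$, let $\|f\|_{U^s(Y)}$ be its Gowers norm on $\Z$, divided by that of $1_{[1,Y]}$. It is a translation invariant norm for $s\ge2$. We use three standard facts about bounded functions supported in $[-CY,CY]$ (see \cite{GT}, \cite{FH}). The norm is small if $\sum|f|/Y$ is small. If it tends to $0$, then so does the norm of the restriction of $f$ to any progression of fixed modulus. If it tends to $0$, then $f$ is asymptotically orthogonal to $(s-1)$-step nilsequences, in the sense of (iii) below.

The next statement combines the generalised von Neumann theorem (\cite{GT}, Proposition 7.1) with the inverse theorem \cite{GTZ}. The latter is used in the relative form of \cite{DK}, which needs only a linear forms condition on the majorant.

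\begin{Prop}[\cite{GT}, \cite{GTZ}, \cite{DK}]\label{transfer}
Given $C$, there are integers $s\geq1$ and $D\ge J$ with the following property. Let $\nu:\Z\to\R_{\ge0}$ and $f_1,\dots,f_J:\Z\to\C$ depend on $Y\to\infty$. Assume that:

(i) for every fixed family of at most $D$ non-zero, pairwise non-proportional, integral linear forms $\psi_h$ on some $\Z^m$, we have
$$\sum_{x\in\K\cap\Z^m}\prod_h\nu(\psi_h(x)+b_h)=\vol\K+o(Y^m),$$
uniformly for $b_h\in\Z$ and convex $\K$ in a ball of radius $O(Y)$ about $0$;

(ii) each $f_j$ is supported in $[-CY,CY]$ and $f_j\ll\nu$;

(iii) for some $j$ and every fixed $s$-step nilmanifold $G/\Gamma$, we have $\sum_mf_j(m)F(g^mx)=o(Y)$, uniformly for $g\in G$, $x\in G/\Gamma$ and $F$ of bounded Lipschitz norm.

Then $\sum_{z\in\K\cap M}\prod_jf_j(\ell_j(z))=o(Y^n)$, uniformly for convex $\K$.
\end{Prop}

\begin{Prop}[\cite{FH}, structure theorem]\label{structure}
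For $s\ge2$ and $\epsilon>0$ there are $q\in\Z_{>0}$ and $c>0$ with the following property. For large $Y$, every multiplicative $g$ with $|g|\le1$ can be written on $[1,Y]$ as $g_{\rm st}+g_{\rm un}$, where $|g_{\rm st}|\le1$, $\|g_{\rm un}\|_{U^s(Y)}\le\epsilon$ and $|g_{\rm st}(m+q)-g_{\rm st}(m)|\le c/Y$ for $1\le m\le Y-q$.
\end{Prop}

\begin{Prop}[\cite{Ed}]\label{edmonds}
A finite family of vectors can be partitioned into two independent families if every subfamily $F$ satisfies $|F|\le2\operatorname{rank}F$.
\end{Prop}

\section{Integral points and Peyre's constant}

Call a tuple $x=(x_\rho)$ of positive integers {\em reduced} if, for every prime $p$, the rays $\rho$ with $p\mid x_\rho$ are the rays of a cone of $\Sigma$. Since $\Sigma$ is smooth and complete, every $t\in T(\Q)$ is uniquely of the form $\varepsilon\prod_\rho v_\rho(x_\rho)$ with $\varepsilon\in\{\pm1\}^n$ and $x$ reduced (cf. \cite{Sa}). We put
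$$\Log x=\sum_\rho(\log x_\rho)v_\rho=\log|t|\in N_\R .$$

\begin{Lem}\label{lattice}
We have $M_t=\{z\in M:\prod_{\rho\in\Sigma_j}x_\rho\text{ divides }\ell_j(z)\text{ for all }j\}$.
\end{Lem}
\begin{proof}
Let $\sigma$ be a maximal cone. Let $t_\rho$ $(\rho\subset\sigma)$ be the coordinates on the corresponding chart, and write covectors as $\sum y_\rho\,dt_\rho$. The covector attached to $z$ is $\sum L_\rho(z)\,dt_\rho/t_\rho$, so
\begin{equation}\label{chart}
L_\rho(z)=t_\rho y_\rho\qquad(\rho\subset\sigma).
\end{equation}
Given $p$, choose $\sigma$ containing all $\rho$ with $p\mid x_\rho$. Then $t_\rho$ and $x_\rho$ have the same $p$-adic valuation. Hence $M_t\otimes\Z_p$ consists of the $z\in M\otimes\Z_p$ with $x_\rho\mid L_\rho(z)$ for all $\rho$. Finally, the two $x_\rho$ in a block of size two are coprime.
\end{proof}

Consider the product of simplices
$$\Pi=\Big\{a\in\R_{\ge0}^r:\sum_{\rho\in\Sigma_j}a_\rho\le1\text{ for all }j\Big\}.$$
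The map $a\mapsto\sum a_\rho v_\rho$ sends $\Z^r$ onto $N$, with kernel the dual of $\Pic V$. Let $\kappa$ be the volume of $\{a\in\Pi:\sum a_\rho v_\rho=0\}$, normalized by this kernel. It is positive because $\Sigma$ is complete. Put
$$\Sing=\prod_p\Big(1-\frac1p\Big)^b\,\frac{\#V(\F_p)}{p^n}>0 .$$

\begin{Prop}\label{peyre}
The class $-K_X$ is big, and
$$c(X)=\frac{\kappa\,v_\infty\,\Sing}{2n^b}\prod_p(1-p^{-n}).$$
\end{Prop}
\begin{proof}
Let $D_\rho\subset X$ be the preimage of the toric divisor of $\rho$. An effective divisor on $X$ is linearly equivalent to a $T$-invariant one. An invariant prime divisor is either some $D_\rho$, or the closure of $T\times\{G=0\}$ for an irreducible form $G(z)$. Such a form is a section of $(\deg G)\zeta$. By (\ref{chart}), its order along $D_\rho$ is the multiplicity of $L_\rho$ in $G$. Hence $\Eff(X)$ is generated by the $D_\rho$ and the classes $\zeta-\sum_{\rho\in\Sigma_j}D_\rho$ (see also \cite{HS}). These generators add up to $J\zeta$, so $\zeta$ is big.

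The slice $\zeta=d$ of the dual cone has volume $\kappa d^b$. Therefore
$$\alpha(X)=\frac1{b!}\int_{\Eff(X)^\vee}e^{\langle K_X,y\rangle}dy=\frac{\kappa}{n^{b+1}}.$$
The Galois action on the Picard group is trivial, so
$$c(X)=\alpha(X)\,\omega_\infty\prod_p\Big(1-\frac1p\Big)^{b+1}\frac{\#X(\F_p)}{p^{2n-1}},$$
where $\omega_\infty$ is the real density. Polar coordinates in the fibres give $\omega_\infty=nv_\infty/2$. Since $\#X(\F_p)=\#V(\F_p)(p^n-1)/(p-1)$, the formula follows.
\end{proof}

For a region $\K$ and $\xi\in M_\R$ we define
$$S(\K,\xi)=\sum_{z\in\K\cap M^\circ}\ \sum_xe^{i\langle\xi,\Log x\rangle},$$
where $x$ runs over the reduced tuples satisfying the divisibility conditions of Lemma \ref{lattice}.

Write the indicator function of reduced tuples as $\sum_{d\mid x}\mu_\Sigma(d)$, with divisibility taken coordinatewise. The function $\mu_\Sigma$ is multiplicative and its local factors are bounded by $2^r$. If $\mu_\Sigma(d)\ne0$, then the $d_\rho$ are squarefree and no prime divides exactly one of them. In that case the tuple $k(d)$ given by $k_j=\prod_{\rho\in\Sigma_j}d_\rho$ is {\em admissible}, by which we mean that each $k_j$ is cubefree and $|k|:=\prod_jk_j$ is squarefull. We obtain
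\begin{equation}\label{mobius}
S(\K,\xi)=\sum_d\mu_\Sigma(d)\,e^{i\langle\xi,\Log d\rangle}\,S_{k(d)}(\K,\xi),
\end{equation}
where
$$S_k(\K,\xi)=\sum_{\substack{z\in\K\cap M^\circ\\ k_j\mid\ell_j(z)}}\prod_jh_j\Big(\frac{|\ell_j(z)|}{k_j}\Big),$$
$$h_j=1*\lambda_j,\qquad \lambda_j(m)=\sum_{\prod_{\rho\in\Sigma_j}x_\rho=m}\ \prod_{\rho\in\Sigma_j}x_\rho^{\,iL_\rho(\xi)}.$$
These functions are multiplicative, with $|\lambda_j|\le\tau_{r_j}$ and $|h_j|\le\tau_{r_j+1}$.

\section{Light rays}

We call a ray $\rho$ {\em light} if there are $u,u'\in M$ such that $L_\rho(u)L_\rho(u')\ne0$, while $L_{\rho'}(u)L_{\rho'}(u')=0$ for every other ray $\rho'$. In the terminology of \cite{GT}, the system has complexity at most one at $L_\rho$. A light ray is alone in its block. For a subspace $E\subset M_\R$, let $r(E)$ be the number of rays with $L_\rho|_E\ne0$.

\begin{Lem}\label{light}
If $r(E)<2\dim E$, then $L_\rho|_E\ne0$ for some light ray $\rho$.
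\end{Lem}
\begin{proof}
Replacing $E$ by the common kernel of the $L_\rho$ that vanish on it, we may assume that $E$ is rational. We may further assume that $E$ is minimal among the rational subspaces satisfying the inequality.

Let $\mathcal F$ be the family of the non-zero forms $L_\rho|_E$. It is not empty, since the $v_\rho$ span $N_\R$. Take a non-empty subfamily $F$, with common kernel $E'\subsetneq E$. By minimality $r(E')\ge2\dim E'$, so
$$|F|\le r(E)-r(E')\le2\operatorname{rank}F-1 .$$
Thus we may repeat one member $L_\rho$ of $\mathcal F$ and still apply Proposition \ref{edmonds}. Each of the two independent families obtained contains one copy of $L_\rho$. Choose $u\in E\cap M$ killing all members of the first family except $L_\rho$, and choose $u'$ likewise for the second. These vectors show that $\rho$ is light.
\end{proof}

Matroid partition has been used in a similar way for diagonal equations \cite{LPW}. Put $\beta_\rho=1-\frac1{10n}$ if $\rho$ is light, $\beta_\rho=2-\sqrt2$ otherwise, and
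$$\Phi(\eta)=\prod_\rho(1+|L_\rho(\eta)|)^{-\beta_\rho}.$$

\begin{Prop}\label{integrable}
The function $\Phi$ is integrable on $M_\R$.
\end{Prop}
\begin{proof}
For $E\ne0$, let $\beta(E)$ be the sum of the $\beta_\rho$ with $L_\rho|_E\ne0$. We claim that $\beta(E)\ge\dim E+\frac1{20}$. Let $E'\subset E$ be the common kernel in $E$ of the light forms. At least $\dim E-\dim E'$ light forms are non-zero on $E$. If $E'\ne0$, Lemma \ref{light} gives $r(E')\ge2\dim E'$, hence
$$\beta(E)\ge\dim E-\dim E'-\tfrac1{10}+(4-2\sqrt2)\dim E'\ge\dim E+\tfrac1{20}.$$
Suppose $E'=0$. The forms $L_\rho|_E$ span $E^*$ positively, so $r(E)\ge\dim E+1$. Thus $\beta(E)\ge\dim E-\frac1{10}+2-\sqrt2$, and the claim is proved.

The rest is power counting, as in \cite{We}. Given $\eta$, list the forms by increasing $|L_\rho(\eta)|$ and extract a basis $L_1,\dots,L_n$ greedily. Put $w_0=1$ and $w_l=1+|L_l(\eta)|$, and let $E_l$ be the common kernel of $L_1,\dots,L_{l-1}$. The $w_l$ are non-decreasing, and a form which is non-zero on $E_l$ has $1+|L_\rho(\eta)|\ge w_l$. By the claim, $\beta(E_l)\ge(1+\frac1{20n})(n-l+1)$. Therefore
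$$\Phi(\eta)\le\prod_l\Big(\frac{w_l}{w_{l-1}}\Big)^{-\beta(E_l)}\le\prod_lw_l^{-1-\frac1{20n}}.$$
Only finitely many bases occur, and for each of them the right side is integrable.
\end{proof}

\section{Upper bounds}

This section is devoted to the following estimate.

\begin{Prop}\label{upper}
Fix $A>0$. For every region $\K$ and $|\xi|\le C$ we have
$$S(\K,\xi)\ll\vol(\K)(\log B)^r\,\Phi(\xi\log B)+B^n(\log B)^{-A}.$$
\end{Prop}

\subsection{A sieve bound}

We need a bound of the type proved in \cite{Sh} and \cite{NT}, uniform in $k$. The proof is Shiu's.

\begin{Lem}\label{shiu}
There are $\epsilon\in(0,1)$ and $c_0>0$ with the following property. Let $g_j\ge0$ be multiplicative with $g_j(p^a)\le\min(9^a,(a+1)^2p^{\epsilon a})$. Let $k$ be admissible with $|k|\le B^\epsilon$, and put $\varrho(k)=\prod_{p\mid |k|}c_0p^{-2}$. Then for every region $\K$,
$$\sum_{\substack{z\in\K\cap M^\circ\\ k_j\mid\ell_j(z)}}\prod_jg_j\Big(\frac{|\ell_j(z)|}{k_j}\Big)\ll\varrho(k)\vol(\K)\prod_j\mathcal M(g_j)+B^{n-\epsilon},$$
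where $\mathcal M(g)=\exp\sum_{p\le B}(g(p)-1)/p$.
\end{Lem}
\begin{proof}
Put $\theta=1/(80J)$ and $\epsilon=\theta/(J+1)$. Let $G(z)$ be the summand and $P=\prod_j|\ell_j(z)|/k_j$. Then $P\le B^{J+1}$ and $G(z)\ll B^{2\theta}$. Multiply the exact prime power factors of $P$ together, in increasing order of the primes, for as long as the product stays at most $B^{1/10}$. Call the result $a$. It factors as $\prod a_j$, where $a_j$ is the corresponding part of $|\ell_j(z)|/k_j$. Let $\varpi$ be the least prime factor of $P/a$, or $\infty$ if $P=a$. Let $\varpi_0$ be a constant to be chosen below.

If $\varpi\le B^\theta$ and $a\le B^{1/20}$, then some $\ell_j(z)$ is divisible by a power of $\varpi$ exceeding $B^{4\theta}$. If $\varpi\le\varpi_0$ and $a>B^{1/20}$, then some $\ell_j(z)$ has a $\varpi_0$-smooth divisor exceeding $B^{4\theta}$. There are $O(B^{n-3\theta})$ points $z$ of these two kinds, and they contribute $O(B^{n-\theta})$.

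Put a remaining point in class $0$ if $\varpi>B^\theta$, and in class $s\ge1$ if $B^{\theta/(s+1)}<\varpi\le B^{\theta/s}$. In class $s$ the integer $P/a$ has $O(s+1)$ prime factors, so $G(z)\le e^{c_1(s+1)}\prod g_j(a_j)$ with $c_1$ depending only on $J$.

Let $\delta(m)$ be the density of the lattice $\{z:m_j\mid\ell_j(z)\text{ for all }j\}$. Given $s$ and $(a_j)$, the point $z$ lies in this lattice for $m_j=a_jk_j$. Moreover, no prime $p\le B^{\theta/(s+1)}$ with $p\nmid a|k|$ divides any $\ell_j(z)$. Such a prime excludes a proportion $J/p+O(p^{-2})$ of the lattice. A set of period $q\le B$ is counted in $\K$ with error $O(qB^{n-1})$. Hence the upper bound sieve of level $B^{1/10}$ bounds the number of these $z$ by
$$\ll\vol(\K)\,\delta\big((a_jk_j)_j\big)\Big(\frac{s+1}{\log B}\cdot\frac{a|k|}{\varphi(a|k|)}\Big)^J+B^{n-1/2}.$$
The last term, multiplied by $B^{2\theta}$ and summed over $s$ and $(a_j)$, is negligible.

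For $s\ge1$ we have $a>B^{1/20}$, and $a$ is $B^{\theta/s}$-smooth. Insert the factor $(aB^{-1/20})^{\epsilon_1}\ge1$, where $\epsilon_1=20(c_1+1)s/\log B$. This factor equals $a^{\epsilon_1}e^{-(c_1+1)s}$. As $B^{\theta/s}>\varpi_0$, we have $\epsilon_1\le1/(12J)$ if $\varpi_0$ is large enough. In the range $p\le B^{\theta/s}$, both $p^{\epsilon_1}$ and $\sum_p(p^{\epsilon_1}-1)/p$ are bounded. For $s=0$, take $\epsilon_1=0$ and the range $p\le B$.

Now bound the sum over $(a_j)$ by an Euler product. If $\sum e_j\ge2$ and $e=\max e_j$, then $\delta((p^{e_j})_j)\ll p^{-\max(2,e)}$. Use the first bound on $g_j$ when all exponents of $p$ in the $a_j$ are at most $2$, and the second bound otherwise. Since $J(\epsilon+\epsilon_1)\le1/3$, the Euler factor is $1+\sum_jg_j(p)p^{\epsilon_1-1}+O(p^{-2})$ for $p\nmid|k|$, and $O(p^{-2})$ for $p\mid|k|$. So class $s$ contributes $O\big((s+1)^Je^{-s}\varrho(k)\vol(\K)\prod\mathcal M(g_j)\big)$. Summing over $s$ completes the proof.
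\end{proof}

\subsection{Smoothing along a light ray}

\begin{Lem}\label{model}
Let $Y\asymp B$, let $Q$ be a fixed positive power of $\log B$, and let $0<|\theta|\ll1$. Put $h(m)=\sum_{d\mid m}d^{i\theta}$. There is a function $h^\sharp$ on $[1,Y]$ such that
$$|h^\sharp(m)|\le2\Big(1+\frac1{|\theta|\log Q}\Big)\tau(m_{Q^2}),$$
$$\sup_\alpha\Big|\sum_{m\le Y}(h-h^\sharp)(m)e(\alpha m)\Big|\ll YQ^{-1/2}(\log Y)^2 .$$
\end{Lem}
\begin{proof}
Put
$$h^\sharp(m)=\sum_{d\mid m,\ d\notin(Q,Y/Q]}d^{i\theta}+\frac{\#\{d\mid m:Q<d\le Q^2\}}{\log Q}\int_Q^{Y/Q}x^{i\theta}\frac{dx}x .$$
The first bound holds because $d>Y/Q$ implies $m/d<Q$. For the second, we show that there is a number $I(\alpha)$ such that, for every interval $\mathcal J\subset(Q,Y/Q]$,
\begin{equation}\label{typeI}
\sum_{d\in\mathcal J}\ \sum_{m\le Y,\ d\mid m}e(\alpha m)=I(\alpha)\int_{\mathcal J}\frac{dx}x+O(YQ^{-1/2}\log Y).
\end{equation}
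The lemma then follows from partial summation in $d$ and from the case $\mathcal J=(Q,Q^2]$.

Write $\alpha=a/q+\beta$ with $(a,q)=1$, $q\le YQ^{-1/2}$ and $|\beta|\le Q^{1/2}/(qY)$. If $q>Q^{1/2}$, take $I(\alpha)=0$. Indeed, by \cite{Va} (Lemma 2.2) the left side is
$$\ll\sum_{d\le Y/Q}\min(Y/d,\|d\alpha\|^{-1})\ll(Y/q+Y/Q+q)\log Y .$$
Suppose $q\le Q^{1/2}$, and take $I(\alpha)=q^{-1}\int_0^Ye(\beta x)dx$. We have $|d\beta|\le1/(2q)$. For $q\nmid d$ this gives $\|d\alpha\|\ge\frac12\|da/q\|$, so these $d$ contribute $O(YQ^{-1}\log Y)$. For $q\mid d$ the inner sum is $qI(\alpha)/d+O(1)$. Since $\sum_{d\in\mathcal J,\,q\mid d}1/d=q^{-1}\int_{\mathcal J}dx/x+O(1/Q)$, we get (\ref{typeI}).
\end{proof}

\begin{Lem}\label{neumann}
Suppose that $\Sigma_1$ consists of a light ray. Let $f_j:\Z\to\C$ be finitely supported, with $f_j(0)=0$ and $f_j(m)\ll\tau(|m|)^2\log B$. For every $A$ there is $A'$ such that, if $\|\hat f_1\|_\infty\ll B(\log B)^{-A'}$, then for every region $\K$,
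$$\sum_{z\in\K\cap M}\prod_jf_j(\ell_j(z))\ll B^n(\log B)^{-A}.$$
\end{Lem}
\begin{proof}
Take $u,u'$ as in the definition of a light ray, and put $Z=\lfloor B(\log B)^{-A'/2}\rfloor$. Replace $z$ by $z+lu+l'u'$ in the summand, with $1\le l,l'\le Z$. This changes $O(B^{n-1}Z)$ terms. By Cauchy--Schwarz and (\ref{moments}), the error is $O(B^n(\log B)^{O(1)-A'/4})$.

The new summand has the shape $f_1(\ell_1(z)+al+a'l')G_z(l)G'_z(l')$, with non-zero integers $a,a'$. By Fourier inversion and Parseval, its sum over $l,l'$ is at most $\|\hat f_1\|_\infty\|G_z\|_2\|G'_z\|_2$. Summing over $z$ by (\ref{moments}) and dividing by $Z^2$, we get $O(\|\hat f_1\|_\infty Z^{-1}B^n(\log B)^{O(1)})$. The exponents $O(1)$ do not depend on $A'$, so it suffices to take $A'$ large.
\end{proof}

\subsection{Proof of Proposition \ref{upper}}

We first show that, for any fixed $A$ and admissible $k$ with $|k|\le(\log B)^A$,
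\begin{equation}\label{upperk}
S_k(\K,\xi)\ll\varrho(k)\vol(\K)(\log B)^r\Phi(\xi\log B)+B^n(\log B)^{-A}.
\end{equation}
Put $\theta_j=\ell_j(\xi)$. For each light block with $|\theta_j|\ge1/\log B$, replace $h_j$ by the function $h_j^\sharp$ of Lemma \ref{model}. Here $Y\asymp B$ bounds all $|\ell_j|$ on $\K$, and $Q$ is a large power of $\log B$. Apply Lemma \ref{neumann} to one block at a time, with functions of $|m|/k_j$ that vanish unless $|m|/k_j$ is an integer in $[1,Y]$. The total error is $O(B^n(\log B)^{-A})$.

Now take absolute values and apply Lemma \ref{shiu}. It remains to check that the $j$-th block contributes a factor
$$\ll(\log B)^{r_j}\prod_{\rho\in\Sigma_j}(1+|\theta_j|\log B)^{-\beta_\rho}.$$
If $|\theta_j|<1/\log B$, this follows from $|h_j(p)|\le r_j+1$. If $h_j$ has been replaced, the factor is $O(\log Q+1/|\theta_j|)$. This is acceptable because $\beta_\rho<1$ and $\theta_j\ll1$.

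In the remaining case put $m=r_j+1$. Then $|h_j(p)|$ is $|1+p^{i\theta_j}|$ or $|1+p^{i\theta_j}+p^{-i\theta_j}|$. So $|h_j(p)|^2-m$ is a non-negative combination of $\cos(l\theta_j\log p)$, $l=1,2$. The formula $\sum_{p\le B}\cos(\theta\log p)/p=\log|\sum_{d\ge1}d^{-1-1/\log B-i\theta}|+O(1)$ gives
$$\sum_{\exp(1/|\theta_j|)<p\le B}\frac{\cos(l\theta_j\log p)}p\le O(1).$$
Use $|h_j(p)|\le(|h_j(p)|^2+m)/(2\sqrt m)$ for these primes, and $|h_j(p)|\le m$ for the smaller ones. We find
$$\mathcal M(|h_j|)\ll(\log B)^{r_j}(|\theta_j|\log B)^{-(m-\sqrt m)}.$$
Since $m-\sqrt m\ge r_j(2-\sqrt2)$, this proves (\ref{upperk}).

Next we truncate (\ref{mobius}). Let $q$ be the product of the primes dividing some $d_\rho$, and suppose $q>(\log B)^{A_1}$. If $z$ occurs in $S_{k(d)}$, then $q^2\mid\prod\ell_j(z)$. So some divisor $q'\ge q^{1/J^2}$ of $q$ divides two of the $\ell_j(z)$, or has its square dividing one of them. In all, there are $O(B^n(\log B)^{-A_1/J^2})$ such $z$. Each of them contributes at most $\prod\tau(|\ell_j(z)|)^{O(1)}$ to (\ref{mobius}). By Cauchy--Schwarz and (\ref{moments}), the terms with $q>(\log B)^{A_1}$ total $O(B^n(\log B)^{-A})$ when $A_1$ is large.

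At most $(\log B)^{rA_1}$ tuples $d$ remain. We apply (\ref{upperk}) to them with a larger value of $A$, and conclude because
\begin{equation}\label{converge}
\sum_d|\mu_\Sigma(d)|\varrho(k(d))=\prod_p(1+O(p^{-2}))<\infty .
\end{equation}
\qed

\section{Correlations}

Put $\Psi(\eta)=\int_\Pi e^{i\sum_\rho a_\rho L_\rho(\eta)}da$. This is a product of integrals $\Psi_j(\eta)$ over simplices, one for each block.

\begin{Prop}\label{limit}
For a fixed bounded convex set $\K$ and fixed $\eta\in M_\R$,
$$S(B\K,\eta/\log B)=\big(\Sing\vol(\K)\Psi(\eta)+o(1)\big)B^n(\log B)^r .$$
\end{Prop}

This is a statement of the kind proved in \cite{Ma1} and \cite{Ma2}, and we follow the general strategy of those papers. We give a proof because our multiplicative functions depend on $B$. We begin with the large primes.

\begin{Lem}\label{uniform}
Fix $s\ge2$ and $\delta>0$. Let $\lambda$ be multiplicative, with $|\lambda|\le\tau$, and supported on the integers having no prime factor $\le B^\delta$. Put $g=1*\lambda$ and $\bar g(Y)=\sum_{d\le Y}\lambda(d)/d$. Then $g$ and $\bar g$ are bounded on $[1,B^2]$. Uniformly in $\lambda$ and in $B^{1/2}\le Y\le B^2$, we have $\bar g(Y')=\bar g(Y)+o(1)$ for $Y'\asymp Y$, and
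$$\|(g-\bar g(Y))1_{[1,Y]}\|_{U^s(Y)}=o(1).$$
\end{Lem}
\begin{proof}
Let $\Omega(m)$ count the prime factors $>B^\delta$ of $m$ with multiplicity. It is bounded for $m\le B^3$. Also, only $O(Y/\log B)$ integers up to $Y$ are free of primes $\le B^\delta$. These two facts give all the assertions but the last.

On a bounded set of exponents, $3^\Omega$ is a fixed linear combination of functions $\omega^\Omega$, with $\omega$ a root of unity. Hence $g$ is a fixed linear combination of the multiplicative functions $(\omega/3)^\Omega g$, which are bounded by $1$. Since $\bar g$ depends linearly on $g$, we may assume $|g|\le1$. The function $\lambda=g*\mu$ is still bounded on $[1,B^2]$ and satisfies the same support condition.

Take $\epsilon>0$, and let $q,c,g_{\rm st},g_{\rm un}$ be as in Proposition \ref{structure}. For every progression $\mathcal P\subset[1,Y]$ of modulus $q$,
$$\sum_{m\in\mathcal P}g(m)=\sum_{d\le Y}\lambda(d)\Big(\frac{|\mathcal P|}d+O(1)\Big)=|\mathcal P|\,\bar g(Y)+o(Y).$$
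Extend all functions by zero outside $[1,Y]$. For a small fixed $\delta'>0$, let $\mathcal Af(m)$ be the average of $f(m+ql)$ over $1\le l\le\delta'Y$. For all but $O(q\delta'Y)$ values of $m\in[1,Y]$, we have $\mathcal Ag=\bar g(Y)+o(1)$ and $\mathcal Ag_{\rm st}=g_{\rm st}+O(c\delta')$. At these points
$$g-\bar g(Y)=g_{\rm un}-\mathcal Ag_{\rm un}+O(c\delta')+o(1).$$
Since $\mathcal A$ does not increase the Gowers norm, the norm in question is at most $3\epsilon$ for small $\delta'$ and large $B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{limit}]
Fix an admissible $k$. For $z\in M\otimes\Z_p$ put
$$c_p(z)=\prod_j\tau_{r_j+1}\big(p^{v_p(\ell_j(z)/k_j)}\big),$$
with the value $0$ if an exponent is negative. Let $\Sing_k=\prod_p(1-1/p)^r\int c_p(z)dz$. We shall prove that
\begin{equation}\label{limitk}
S_k(B\K,\eta/\log B)=\big(\Sing_k\vol(\K)\Psi(\eta)+o(1)\big)B^n(\log B)^r .
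\end{equation}
Take $s,D$ from Proposition \ref{transfer}. Fix a large number $u$, and put $R=B^{1/(10D)}$ and $y=R^{1/u}$. Let the integer $w$ tend to infinity with $B$, sufficiently slowly, and put $W=\prod_{p\le w}p^w$. Let $\D$ be the set of positive integers with all prime factors in $(w,y]$. The constants in the terms $O(e^{-u})$ below are independent of $u$.

\medskip
{\em Step 1: truncation.} Factor $h_j=h_j'h_j''g_j$ according to the primes in $[2,w]$, $(w,y]$ and $(y,\infty)$. Replace $h''_j$ by
$$h_j^*(m)=\sum_{d\mid m,\ d\in\D,\ d\le R}\lambda_j(d).$$
This changes $h_j(m)$ only if $m_y>R$, so the change is at most $e^{-u}\tau_{r_j+1}(m)\,m_y^{1/\log y}$. By Lemma \ref{shiu}, the total error is $O(e^{-u}B^n(\log B)^r)$.

Next discard the $z$ with $p^w\mid\ell_j(z)$ for some $j$ and some $p\le w$. Apply Lemma \ref{shiu} with the function $\tau_{r_j+1}(m)2^{\epsilon v_p(m)}$ in the $j$-th place. The error is $O(w2^{-\epsilon w}B^n(\log B)^r)$.

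The remaining $z$ fill out certain classes $z_0$ modulo $W$. On such a class, the factors $h'_j$ and the conditions $k_j\mid\ell_j(z)$ give the constant weight $(1+o(1))c(z_0)$, where $c(z_0)=\prod_{p\le w}c_p(z_0)$. By the Chinese remainder theorem,
\begin{equation}\label{small}
W^{-n}\sum_{z_0}c(z_0)=(\Sing_k+o(1))\big(W/\varphi(W)\big)^r .
\end{equation}
The factors $h_j^*g_j$ are not affected by the division by $k_j$.

\medskip
{\em Step 2: short divisor sums.} Put $\Lambda_j=\sum_{d\in\D,\,d\le R}\tau_{r_j}(d)/d$. Inserting the factor $(d/R)^{1/\log y}$, we see that
\begin{equation}\label{rankin}
\sum_{d\in\D,\ d>R}\frac{\tau_{r_j}(d)}d\ll e^{-u}\Big(\frac{\log y}{\log w}\Big)^{r_j}.
\end{equation}
So $\Lambda_j\asymp(\log y/\log w)^{r_j}$, which is the order of the complete sum over $\D$.

Take a fixed family of forms $\psi_h$ as in Proposition \ref{transfer} (i). Take also integers $b_h$, indices $j(h)$, and coefficients $\gamma_h\ll\tau_{r_{j(h)}}$ supported on $\D\cap[1,R]$. We claim that, for convex $\K'\subset\R^m$ in a ball of radius $O(B/W)$,
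\begin{equation}\label{short}
\sum_{x\in\K'\cap\Z^m}\prod_h\ \sum_{d\mid W\psi_h(x)+b_h}\gamma_h(d)=\vol(\K')\prod_h\sum_d\frac{\gamma_h(d)}d+o\Big(\frac{B^m}{W^m}\prod_h\Lambda_{j(h)}\Big).
\end{equation}
Expand the product over tuples $(d_h)$. Each tuple imposes conditions of period at most $R^D=B^{1/10}$, so the errors from counting lattice points are negligible. For $p>w$, the forms $W\psi_h$ are non-zero and pairwise independent modulo $p$. If the $d_h$ are pairwise coprime, the conditions therefore have density $1/\prod d_h$. If $p$ divides at least two of the $d_h$, with largest exponent $e$, then the density at $p$ is at most $p^{-e-1}$, and so is the $p$-part of $1/\prod d_h$. Such exponents add $O(p^{-2})$ to the Euler factor at $p$. Hence the tuples that are not pairwise coprime contribute $O(w^{-1}(B/W)^m\prod\Lambda_{j(h)})$ to each side. This proves (\ref{short}).

\medskip
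{\em Step 3: the large primes.} Fix a class $z_0$, with $|z_0|\ll W$. Put $b_j=\ell_j(z_0)$ and write $z=z_0+Wz'$. Note that $W\nmid b_j$. With all sums taken over $d\in\D$ such that $d\le R$ and $d\mid Wm+b_j$, define
$$\nu_j(m)=\frac1{\Lambda_j}\sum_d\tau_{r_j}(d),\qquad f_j(m)=\frac{g_j(|Wm+b_j|)}{\Lambda_j}\sum_d\lambda_j(d),$$
$$f_j^\sharp(m)=\frac1{\Lambda_j}\sum_d\lambda_j(d)\,\bar g_j(B/d).$$
We restrict $f_j$ and $f_j^\sharp$ to an interval $|m|\ll B/W$ containing all values $\ell_j(z')$ that occur. By (\ref{short}), the function $\nu=J^{-1}\sum\nu_j$ satisfies Proposition \ref{transfer} (i) with $Y=B/W$. By Lemma \ref{uniform}, we have $f_j,f_j^\sharp\ll_u\nu$.

Let us check condition (iii) for $f_j-f_j^\sharp$. For a given $d$, the relevant $m$ form a progression $m_0+dl$. Then $(Wm+b_j)/d=Wl+b'$ for some integer $b'$. As $d$ is $y$-smooth, $g_j(|Wm+b_j|)=g_j(|Wl+b'|)$. So $d$ contributes $\lambda_j(d)/\Lambda_j$ times
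$$\sum_l\big(g_j(|Wl+b'|)-\bar g_j(B/d)\big)\,F\big((g^d)^lg^{m_0}x\big).$$
Here $l$ runs over an interval of length $O(B/(dW))$, which we split according to the sign of $Wl+b'$. By Lemma \ref{uniform}, the first factor has $U^{s+1}(B/(dW))$ norm $o(1)$, provided that $w$ grows slowly enough. The second factor is a nilsequence on the same nilmanifold, with the same $F$. The sum is therefore $o(B/(dW))$, uniformly in $d$. Summing over $d$ gives $o(B/W)$, as required.

By Proposition \ref{transfer}, we may replace the $f_j$ by the $f_j^\sharp$ one at a time. Then (\ref{short}) gives, uniformly in $z_0$,
\begin{equation}\label{class}
\sum_{\substack{z\in B\K\cap M\\ z\equiv z_0\ (W)}}\prod_j(h_j^*g_j)(|\ell_j(z)|)=\frac{B^n}{W^n}\Big(\vol(\K)\prod_jI_j+o\Big(\prod_j\Lambda_j\Big)\Big),
\end{equation}
where $I_j=\sum_{d\in\D,\,d\le R}\lambda_j(d)\bar g_j(B/d)/d$.

\medskip
{\em Step 4: the main term.} The number $I_j$ is the sum of $\lambda_j(m)/m$ over the $m\le B$ with $(m,W)=1$ and $m_y\le R$. By (\ref{rankin}), the last condition can be dropped with error $O(e^{-u}(\log B/\log w)^{r_j})$. With the weight $1/x$, the numbers $\log x/\log B$ for $x\le B$ and $(x,W)=1$ become equidistributed in $[0,1]$, and their total mass is asymptotic to $\varphi(W)W^{-1}\log B$. By the definition of $\lambda_j$, we get
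$$I_j=\Big(\frac{\varphi(W)}W\log B\Big)^{r_j}\big(\Psi_j(\eta)+O(e^{-u})+o(1)\big).$$
Combine this with (\ref{small}) and (\ref{class}). Letting first $B$ and then $u$ tend to infinity, we obtain (\ref{limitk}).

By the truncation in Section 5.3, together with (\ref{upperk}) and (\ref{converge}), we may pass to the limit termwise in (\ref{mobius}). It remains to compute $\sum_d\mu_\Sigma(d)\Sing_{k(d)}$. This is an Euler product. Its factor at $p$ is $(1-1/p)^r$ times the sum, over reduced tuples $x$ of powers of $p$, of the density of $\{z:x_\rho\mid L_\rho(z)\text{ for all }\rho\}$. As $\Sigma$ is smooth, this density is $1/\prod x_\rho$. The sum is thus
$$\sum_{\sigma\in\Sigma}(p-1)^{-\dim\sigma}=\frac{\#V(\F_p)}{(p-1)^n},$$
and the Euler product equals $\Sing$.
\end{proof}

\section{Proof of the theorem}

Consider the measure
$$\mu_B=\frac1{B^n(\log B)^b}\sum_{x,z}\delta_{(\Log x,\ z/B)}$$
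on $N_\R\times M_\R$. The sum is over reduced $x$ and $z\in M^\circ$ satisfying the divisibility conditions of Lemma \ref{lattice}.

\begin{Prop}\label{local}
(i) Fix $A>0$ and a compact set $\mathcal C\subset N_\R$. Uniformly for $u\in N_\R$ and for convex $\K$ in a fixed ball,
$$\mu_B\big((u+\mathcal C)\times\K\big)\ll\vol\K+(\log B)^{-A}.$$

(ii) The measures $\mu_B$ converge vaguely to $\kappa\,\Sing\,du\,dz$.
\end{Prop}
\begin{proof}
Let $\psi\in C_c^\infty(M_\R)$ and $\phi(u)=\int\psi(\xi)e^{i\langle\xi,u\rangle}d\xi$. Substituting $\xi=\eta/\log B$ and using $r=n+b$, we get
\begin{equation}\label{fourier}
\mu_B(\phi\otimes1_\K)=\int\psi\Big(\frac\eta{\log B}\Big)\frac{S(B\K,\eta/\log B)}{B^n(\log B)^r}\,d\eta .
\end{equation}
Choose $\psi$ such that $\phi\ge1_{\mathcal C}$ everywhere. Translating $\phi$ does not change $|\psi|$. So (i) follows from Propositions \ref{upper} and \ref{integrable}.

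Now fix $\K$ and any $\psi$. For $|\eta|\ll\log B$ we have $\Phi(\eta)\gg(\log B)^{-r}$. By Proposition \ref{upper}, the integrand in (\ref{fourier}) is therefore $O(\Phi(\eta))$. By Proposition \ref{limit} and dominated convergence, $\Psi$ is integrable and (\ref{fourier}) tends to
$$\Sing\vol(\K)\,\psi(0)\int\Psi=\Sing\vol(\K)\int\phi\cdot(2\pi)^{-n}\int\Psi .$$
The function $\Psi$ is the Fourier transform of the function that gives the volumes of the fibres of $\Pi\to N_\R$. That function is continuous at $0$, which is an interior point of the image of $\Pi$. Hence $(2\pi)^{-n}\int\Psi=\kappa$.

Functions $\phi$ of the above kind are dense in the Schwartz space. By (i), the limit formula extends to all $\phi\in C_c^\infty(N_\R)$. Letting $\K$ run over boxes, we get (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal N(B)$ be the number of pairs $(t,z)$ with $t\in T(\Q)$, $z\in M_t\cap M^\circ$ and $\|z\|_t\le B$. By Lemma \ref{lattice},
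$$\mathcal N(B)=B^n(\log B)^b\sum_{\varepsilon\in\{\pm1\}^n}\mu_B(\mathcal R_\varepsilon),\qquad\mathcal R_\varepsilon=\{(u,z):\|z\|_{\varepsilon\exp u}\le1\}.$$
The sets $\mathcal R_\varepsilon$ have boundaries of measure zero, and their volumes add up to $v_\infty$. They are unbounded, so we must show that no mass escapes to infinity.

Write $-u=\sum_{\rho\subset\sigma}u_\rho v_\rho$, with $\sigma$ a maximal cone and $u_\rho\ge0$. Then $t=\varepsilon\exp u$ lies in the compact set $|t_\rho|\le1$ of the chart of $\sigma$. By (\ref{chart}),
$$\|z\|_t\asymp\max_{\rho\subset\sigma}e^{u_\rho}|L_\rho(z)|.$$
Thus $\mathcal R_\varepsilon$ is covered by the sets
$$\{(u,z):l_\rho\le u_\rho\le l_\rho+1,\ |L_\rho(z)|\le Ce^{-l_\rho}\text{ for }\rho\subset\sigma\},$$
indexed by $\sigma$ and $l\in\Z_{\ge0}^n$. By Proposition \ref{local} (i), such a set has mass $O(e^{-\sum l_\rho}+(\log B)^{-n-1})$. Its mass is zero unless all $l_\rho\le\log(CB)$, since $|L_\rho|\ge1$ on $M^\circ$. Hence the sets with $\max l_\rho\ge l_0$ have total mass $O(e^{-l_0})+o(1)$. With Proposition \ref{local} (ii), this gives
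$$\mathcal N(B)\sim\kappa\,\Sing\,v_\infty\,B^n(\log B)^b .$$

A point of $U(\Q)$ corresponds to two primitive vectors $\pm z\in M_t$. The number of points of height at most $B$ is therefore $\frac12\sum_{m\ge1}\mu(m)\mathcal N(B^{1/n}/m)$. The function $\mathcal N$ vanishes for small arguments and $n\ge2$, so dominated convergence applies. The number is asymptotic to
$$\frac{\kappa\,\Sing\,v_\infty}2\prod_p(1-p^{-n})\cdot B\Big(\frac{\log B}n\Big)^b .$$
By Proposition \ref{peyre}, this equals $c(X)B(\log B)^b$.
\end{proof}

\begin{Rque}
Let $V$ be the split del Pezzo surface of degree six. Its rays are generated by $\pm v_1,\pm v_2,\pm v_3$, with $v_1+v_2+v_3=0$. We find $\kappa=\int_{-1}^1\big(\frac{1-|c|}2\big)^3dc=\frac1{16}$. So the number of points of height at most $B$ on the open subset $U$ of the threefold $X$ is asymptotic to
$$\frac{v_\infty}{512}\prod_p\Big(1-\frac1p\Big)^5\Big(1+\frac1p\Big)\Big(1+\frac4p+\frac1{p^2}\Big)\cdot B(\log B)^4 .$$
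\end{Rque}

\begin{thebibliography}{BBDG}
\bibitem[BM]{BM} V. Batyrev, Yu. Manin, {\em Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. 286 (1990).
\bibitem[BT]{BT} V. Batyrev, Yu. Tschinkel, {\em Manin's conjecture for toric varieties}, J. Algebraic Geom. 7 (1998).
\bibitem[BBDG]{BBDG} V. Blomer, J. Br\"udern, U. Derenthal, G. Gagliardi, {\em The Manin--Peyre conjecture for smooth spherical Fano varieties of semisimple rank one}, Forum Math. Sigma 12 (2024).
\bibitem[BBS]{BBS} V. Blomer, J. Br\"udern, P. Salberger, {\em On a certain senary cubic form}, Proc. London Math. Soc. 108 (2014).
\bibitem[BMS]{BMS} T. Browning, L. Matthiesen, A. Skorobogatov, {\em Rational points on pencils of conics and quadrics with many degenerate fibers}, Ann. of Math. 180 (2014).
\bibitem[CT]{CT} A. Chambert-Loir, Yu. Tschinkel, {\em On the distribution of points of bounded height on equivariant compactifications of vector groups}, Invent. Math. 148 (2002).
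\bibitem[DK]{DK} P. Dodos, V. Kanellopoulos, {\em Uniformity norms, their weaker versions, and applications}, Acta Arith. 203 (2022).
\bibitem[Ed]{Ed} J. Edmonds, {\em Minimum partition of a matroid into independent subsets}, J. Res. Nat. Bur. Standards 69B (1965).
\bibitem[FMT]{FMT} J. Franke, Yu. Manin, Yu. Tschinkel, {\em Rational points of bounded height on Fano varieties}, Invent. Math. 95 (1989).
\bibitem[FH]{FH} N. Frantzikinakis, B. Host, {\em Higher order Fourier analysis of multiplicative functions and applications}, J. Amer. Math. Soc. 30 (2017).
\bibitem[GT]{GT} B. Green, T. Tao, {\em Linear equations in primes}, Ann. of Math. 171 (2010).
\bibitem[GTZ]{GTZ} B. Green, T. Tao, T. Ziegler, {\em An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012).
\bibitem[HS]{HS} J. Hausen, H. S\"u\ss, {\em The Cox ring of an algebraic variety with torus action}, Adv. Math. 225 (2010).
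\bibitem[Ho]{Ho} C. Hooley, {\em On a new technique and its applications to the theory of numbers}, Proc. London Math. Soc. 38 (1979).
\bibitem[LPW]{LPW} L. Low, J. Pitman, A. Wolff, {\em Simultaneous diagonal congruences}, J. Number Theory 29 (1988).
\bibitem[Ma1]{Ma1} L. Matthiesen, {\em Correlations of the divisor function}, Proc. London Math. Soc. 104 (2012).
\bibitem[Ma2]{Ma2} L. Matthiesen, {\em Linear correlations of multiplicative functions}, Proc. London Math. Soc. 121 (2020).
\bibitem[NT]{NT} M. Nair, G. Tenenbaum, {\em Short sums of certain arithmetic functions}, Acta Math. 180 (1998).
\bibitem[Pe1]{Pe1} E. Peyre, {\em Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. 79 (1995).
\bibitem[Pe2]{Pe2} E. Peyre, {\em Points de hauteur born\'ee, topologie ad\'elique et mesures de Tamagawa}, J. Th\'eor. Nombres Bordeaux 15 (2003).
\bibitem[Sa]{Sa} P. Salberger, {\em Tamagawa measures on universal torsors and points of bounded height on Fano varieties}, Ast\'erisque 251 (1998).
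\bibitem[Sh]{Sh} P. Shiu, {\em A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. 313 (1980).
\bibitem[Va]{Va} R. C. Vaughan, {\em The Hardy--Littlewood method}, 2nd ed., Cambridge University Press, 1997.
\bibitem[We]{We} S. Weinberg, {\em High-energy behavior in quantum field theory}, Phys. Rev. 118 (1960).
\end{thebibliography}

\end{document}
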